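\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{anysize}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\ee}{\varepsilon}
\newcommand{\Gb}{\overline G}
\newcommand{\dirac}{\boldsymbol\delta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The fractional absorption equation with general boundary singularities. The exact range of Dynkin's classification}
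\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nonnegative solutions of $(-\Delta)^su+u^q=0$ in a bounded $C^2$ domain of $\R^n$, $n\ge2$, that vanish outside the domain, with no condition at the boundary. For $s=1$, a theorem of Mselati, Dynkin and Marcus says that every solution is an increasing limit of solutions with measures as boundary data. We prove that for $0<s<1$ this is true if and only if $q<(n+s)/(n-s)$ or $q>1+2s$. In these ranges a solution $u$ is determined by a boundary trace, whose singular part is the set where the Schr\"odinger equation with potential $u^{q-1}$ has flat solutions. For all other exponents we construct positive solutions that are singular only on a set of Hausdorff dimension zero and dominate no nonzero solution with measure data.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of the theory of nonlocal elliptic equations is concerned with what happens at the boundary. The model operator is the fractional Laplacian
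\begin{equation}
Lu(x)=(-\Delta)^su(x)=c_{n,s}\,P.V.\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy,\qquad 0<s<1 .
\end{equation}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded $C^2$ domain and let $\delta(x)=\dist(x,\Omega^c)$. D\'{\i}az, G\'omez-Castro and V\'azquez \cite{DGV} built a theory of very weak solutions for the Schr\"odinger problem
\begin{equation}\label{PV}\tag{P$_V$}
\begin{dcases}
(-\Delta)^sT+VT=f&\Omega,\\
T=0&\R^n\setminus\Omega,
\end{dcases}
\end{equation}
with $0\le V\in L^1_{loc}(\Omega)$ and $f\delta^s\in L^1(\Omega)$. They found that potentials of size $\delta^{-2s}$ produce \emph{flat} solutions, for which $T/\delta^s$ vanishes at the boundary. The \emph{large} solutions, which blow up there, lie outside their theory.

Here the potential is created by a large solution. We want to describe all solutions $u\ge0$ of
\begin{equation}\label{P}\tag{P}
\begin{dcases}
(-\Delta)^su+u^q=0&\Omega,\\
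u=0&\R^n\setminus\Omega,
\end{dcases}
\end{equation}
where $q>1$. The only global requirement is $u\in L^1(\Omega)$, without which the operator is not defined.

For $s=1$ the question has a long history, see \cite{MVbook}. A solution is called \emph{moderate} if it lies below a harmonic function, and then it is described by a finite measure on $\partial\Omega$. It is called \emph{$\sigma$-moderate} if it is an increasing limit of moderate solutions. Subcritical exponents were treated by Le Gall \cite{LG} and by Marcus and V\'eron \cite{MV}. For the supercritical ones, Dynkin and Kuznetsov \cite{DK} classified the $\sigma$-moderate solutions by a fine trace and asked whether there are any others. The answer is no. This was proved by Mselati \cite{Ms} for $q=2$, by Dynkin \cite{Dy} for $q\le2$, and by Marcus \cite{Ma} for all $q$.

For $s<1$, the problem with interior measures was solved by Chen and V\'eron \cite{CV}. Moderate solutions are studied in \cite{Ab,BJK,NV}. Solutions that blow up on the whole boundary are studied in \cite{Ab,BB,CFQ}, where the exponent $1+2s$ already appears. Nguyen and V\'eron \cite{NV} analyse isolated boundary singularities, for which the critical exponent is
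\[
q_c=\frac{n+s}{n-s}.
\]
To our knowledge, the fractional version of the question of Dynkin and Kuznetsov has remained open. Our main result answers it for every exponent:
\begin{equation}\label{main}
\text{every solution of \eqref{P} is $\sigma$-moderate}\quad\iff\quad q<q_c\ \text{ or }\ q>1+2s .
\end{equation}
Since $n-s>1$, we always have $q_c<1+2s$, so the exceptional interval is never empty.

The positive part of \eqref{main} is contained in Theorems \ref{thm:large} and \ref{thm:sub}. It leads to the classification of solutions by their traces in Theorem \ref{thm:trace}. The singular part of the trace of $u$ is the set of boundary points where the solution of \eqref{PV} with $V=u^{q-1}$ and $f=1$ is flat. For $q>1+2s$ we also characterize the removable boundary sets.

The negative part is Theorem \ref{thm:exotic}, and it has no classical counterpart. At a distance, the operator detects a function only through its mass. When $q\le1+2s$, a solution can store any amount of mass in an arbitrarily small neighbourhood of a boundary point. From inside $\Omega$, such a cluster looks like a point mass on $\partial\Omega$. We replace point masses by clusters infinitely many times. The limit is a solution whose singular set is too small to carry any boundary datum.

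\medskip
{\sc Comment.} Section \ref{sec:prelim} and the first part of Section \ref{sec:mod} collect known material. Several ideas are borrowed. Marcus \cite{Ma} treated $u$ as a positive solution of a Schr\"odinger equation, using Ancona's theory \cite{An}, and extracted from it a boundary measure of finite energy. Proposition \ref{prop:energy} follows that strategy, and its summation is in the spirit of Wolff's inequality \cite{HW}. The convexity device in Proposition \ref{prop:red} is due to Marcus and V\'eron \cite{MV}. The maximal function argument in Section \ref{sec:sub} is modelled on the theory of sublinear integral equations \cite{QV}. The trace follows \cite{DK}.

\section{Preliminaries}\label{sec:prelim}

We write $q'=q/(q-1)$ and $a=2s/(q-1)$, so that $aq=a+2s$. Functions on $\Omega$ are extended by zero, and integrable functions are identified with measures. Measures are nonnegative, $|\omega|$ is the total mass of $\omega$, and $\dirac_\zeta$ is a Dirac mass. Equations and inequalities are understood in distributions. Unless otherwise stated, constants depend only on $n,s,q,\Omega$.

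\subsection{Green and Martin kernels}

Let $D_j=\{\delta>1/j\}$ for $j$ large. Let $D$ be $\Omega$ or one of the $D_j$, and let $d=\dist(\cdot,D^c)$. These sets satisfy the interior and exterior ball conditions with a common radius. Hence, by \cite{CS1,Ku}, with constants independent of $D$,
\begin{equation}\label{green}
G_D(x,y)\asymp|x-y|^{2s-n}\Big(1\wedge\frac{d(x)}{|x-y|}\Big)^s\Big(1\wedge\frac{d(y)}{|x-y|}\Big)^s .
\end{equation}
We write $G=G_\Omega$. With $\Gb(x,y)=d(x)^sd(y)^s(d(x)+d(y)+|x-y|)^{-n}$, this gives
\begin{equation}\label{green2}
c\,\Gb\le G_D\le C\,\Gb+C|x-y|^{2s-n}\chi_{\{|x-y|<d(x)/2\}},\qquad G_D\le C\,d(x)^s|x-y|^{s-n}.
\end{equation}
A \emph{bump at $x$} is a function $0\le\psi\in C_c^\infty(B(x,d(x)/4))$ with $\int\psi=1$ and $\psi\le C_0d(x)^{-n}$, where $C_0=C_0(n)$ is large. For such a function $G_D\psi\asymp\Gb(x,\cdot)$. Given $\zeta\in\partial\Omega$ and $t$ small, $\psi_t$ denotes a bump at the point of the inner normal at distance $t$ from $\zeta$. Thus
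\begin{equation}\label{bump}
G\psi_t(y)\asymp t^s\delta(y)^s(t+|y-\zeta|)^{-n}.
\end{equation}

The Martin kernel is continuous and satisfies
\begin{equation}
K(x,\zeta)=\lim_{y\to\zeta}\frac{G(x,y)}{\delta(y)^s}\asymp\frac{\delta(x)^s}{|x-\zeta|^n}.
\end{equation}
Every $0\le h\in L^1(\Omega)$ with $Lh=0$ in $\Omega$ equals $K\mu=\int K(\cdot,\zeta)\,d\mu(\zeta)$ for a unique finite measure $\mu$ on $\partial\Omega$, and conversely. See \cite{Bo,CS2}, and \cite{Ab,RS} for this normalization. In particular, $K\mu\le K\mu'$ if and only if $\mu\le\mu'$. For small $t$ we have
\begin{equation}\label{layer}
\int_{\{t<\delta<2t\}}K\mu\ge c\,t^s|\mu| .
\end{equation}
Applied to restrictions of $\mu$, this shows that $K\mu$ is unbounded near every point of $\supp\mu$. Finally, let $h=G_Df$ with $f\ge0$ and $\int fd^s\le1$, or let $h=K\mu$ with $|\mu|\le1$. Then \eqref{green} and Minkowski's inequality give
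\begin{equation}\label{Lp}
\int h^pd^s\le C_p\quad(1\le p<q_c),\qquad\int h^p\le C_p\quad\Big(1\le p<\frac n{n-s}\Big).
\end{equation}

\subsection{Standard tools}

We freely use interior regularity, the comparison principle, the solvability of the semilinear Dirichlet problem in $D_j$, and Kato's inequality: if $w$ is continuous and $Lw\le F$, then $Lw_+\le F\chi_{\{w>0\}}$. See \cite{BBy,BJK,CV,RS}.

For an open set $U$ and a bounded potential $V\ge0$, the Green operator of $L+V$ is
\[
G_U^Vf(x)=\mathbb E_x\int_0^{\tau_U}e^{-\int_0^tV(X_r)\,dr}f(X_t)\,dt,
\]
where $X$ is the isotropic $2s$-stable process and $\tau_U$ its exit time. This operator is symmetric. For $f\ge0$, H\"older's inequality gives
\begin{equation}\label{holder}
G_U^Vf\le(G_Uf)^{1/q'}(G_U^{qV}f)^{1/q}.
\end{equation}
If $0\le w\in L^1(\Omega)$ is continuous in $\Omega$ and $Lw+Vw\ge F\ge0$, comparison in $D_j$ gives $w\ge G^V_\Omega F$. If instead $Lw+Vw=0$ in $\Omega$, with $V$ only locally bounded, the Poisson formula in $D=D_j$ reads
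\begin{equation}\label{poisson}
w=G_D^V(F_Dw)\ \text{ in }D,\qquad F_Dw(y)=c_{n,s}\int_{D^c}\frac{w(\eta)}{|y-\eta|^{n+2s}}\,d\eta .
\end{equation}
Note that $F_{D_j}w\to0$ locally uniformly in $\Omega$. The same formula for the constant $1$ on $\R^n$ gives $G_D(F_D1)=1$, and therefore
\begin{equation}\label{one}
G_D(d^{-2s})\le C .
\end{equation}

We need two geometric facts. First, a ball $B(z,r)$ with $z\in D$ and $r\le\diam\Omega$ contains a ball of radius $cr$ on which $d\ge cr$. We call it an \emph{inner ball}. Second, if $r(\cdot)>0$ has Lipschitz constant at most $1/4$ on $D$, then $D$ has a cover by balls $B(z_i,r(z_i))$, $z_i\in D$, with bounded overlap.

\subsection{Local estimates}

For a finite measure $\omega$ on $\R^n$ we set
\[
J_r\omega(x)=\int\frac{d\omega(y)}{(r+|x-y|)^{n+2s}} .
\]
We have $J_r\omega(x)\le C_NJ_{r'}\omega(x')$ whenever $r'+|x-x'|\le Nr$. Also,
\begin{equation}\label{cake}
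J_r\omega(x)\asymp\int_r^\infty\omega(B(x,t))\,t^{-n-2s-1}\,dt .
\end{equation}
The next two lemmas are versions of the estimates behind the boundary Harnack inequality of \cite{BKK1,BKK2}. They are proved in Section \ref{sec:aux}.

\begin{lemma}\label{lem:up}
Let $\mathcal O$ be open, $0\le V\in C(\mathcal O)$, $b\ge0$ and $B=B(x,r)$. Suppose that $\omega$ has a continuous density $p$ in $B$, that $p=0$ in $B\setminus\mathcal O$, and that $L\omega+Vp\le b$ in $B\cap\mathcal O$. Put $A=b+J_r\omega(x)$. Then
\begin{equation}\label{up1}
\int_{\mathcal O\cap B(x,r/2)}Vp\le Cr^nA,\qquad\sup_{B(x,r/2)}p\le Cr^{2s}A .
\end{equation}
If $V$ is bounded, $x\in\mathcal O$ and $U=\mathcal O\cap B(x,r/4)$, then
\begin{equation}\label{up2}
p(x)\le CA\,G_U^V1(x).
\end{equation}
The constants depend only on $n$ and $s$.
\end{lemma}

\begin{lemma}\label{lem:low}
Let $U\subset B(x,r)$ be open and satisfy the exterior ball condition. Suppose that near $\overline U$ the measure $\omega$ has a smooth positive density $p$, and that $V\ge0$ is smooth there.

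\noindent{\rm(i)} If $L\omega+Vp\ge0$ in $U$, then $p\ge c\,J_r\omega(x)\,G_U^V1$ in $U$.

\noindent{\rm(ii)} If moreover $U=B(x,r)$ and $V\le Mr^{-2s}$, then $p(x)\ge c_Mr^{2s}J_r\omega(x)$.

\noindent{\rm(iii)} If $L\omega+p^q\ge0$ in $U=B(x,r)$, then $p(x)\ge c\min\{r^{2s}J_r\omega(x),\,J_r\omega(x)^{1/q}\}$.
\end{lemma}

\section{Moderate solutions and a first reduction}\label{sec:mod}

\subsection{Moderate solutions. A survey of basic properties}

\begin{definition}
A \emph{solution} of \eqref{P} is a function $0\le u\in L^1(\Omega)\cap L^q_{loc}(\Omega)$ with $Lu+u^q=0$ in $\mathcal D'(\Omega)$. It is \emph{moderate} if $u\le K\mu$ for some finite measure $\mu$. It is \emph{$\sigma$-moderate} if it is the limit of an increasing sequence of moderate solutions.
\end{definition}

The sup bound in \eqref{up1}, applied to mollifications, shows that solutions are locally bounded. By interior regularity and the strong maximum principle, a solution is either zero or smooth and positive in $\Omega$. Sub- and supersolutions are assumed nonnegative, integrable and continuous in $\Omega$.

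\begin{definition}
The class $\E$ of measures of \emph{finite energy} consists of the finite measures $\mu$ on $\partial\Omega$ with $\int_\Omega(K\mu)^q\delta^s<\infty$. A Borel set is \emph{polar} if it is null for every $\mu\in\E$.
\end{definition}

\begin{lemma}\label{lem:mod}
Let $\mu$ be a finite measure on $\partial\Omega$.

\noindent{\rm(i)} There is a solution $u_\mu\le K\mu$ that dominates every subsolution lying below $K\mu$.

\noindent{\rm(ii)} Every solution $v\le K\mu$ satisfies $v+G(v^q)=K\mu'$ for some $\mu'\le\mu$.

\noindent{\rm(iii)} If $\mu\in\E$, then $u_\mu$ is the only solution of $v+G(v^q)=K\mu$.
\end{lemma}

\begin{proof}
Solve the equation in $D_j$ with exterior data $K\mu$. The solutions $v_j$ decrease and dominate every subsolution below $K\mu$, which gives (i). In (ii), $K\mu-v\ge G(v^q)$, so $v+G(v^q)$ is an $s$-harmonic function below $K\mu$. If $\mu\in\E$, dominated convergence in $v_j+G_{D_j}(v_j^q)=K\mu$ shows that $u_\mu$ solves the equation in (iii). Any other solution $v$ of it satisfies $0\le u_\mu-v=-G(u_\mu^q-v^q)\le0$.
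\end{proof}

It follows that $\mu\mapsto u_\mu$ is increasing. On $\E$ it is continuous along increasing sequences, and $u_{\mu+\mu'}\le u_\mu+K\mu'$.

\subsection{The $\sigma$-moderate part of a solution}

For a solution $u$ we define
\[
\M(u)=\{\mu\in\E:\ u_\mu\le u\},\qquad u^*=\sup_{\mu\in\M(u)}u_\mu .
\]

\begin{lemma}\label{lem:star}
If $z\le u$ is a subsolution and $z\le K\mu$ for some $\mu\in\E$, then $z\le u^*$. The set $\M(u)$ is closed under maxima, and $u^*$ is a $\sigma$-moderate solution.
\end{lemma}

\begin{proof}
The solutions in $D_j$ with exterior data $z$ increase to a solution $v$ with $z\le v\le\min\{u,K\mu\}$. By Lemma \ref{lem:mod}, $v=u_{\mu'}$ with $\mu'\in\M(u)$.

Now take $z=\max\{u_{\mu_1},u_{\mu_2}\}$ with $\mu_i\in\M(u)$. Then $K\mu'=v+G(v^q)\ge K\mu_i$, so $\mu_1\vee\mu_2\le\mu'$ belongs to $\M(u)$. We can therefore choose an increasing sequence $\mu_j\in\M(u)$ along which $\int u_{\mu_j}$ tends to its supremum. The limit of $u_{\mu_j}$ is a solution. For $\mu\in\M(u)$, the limit of $u_{\mu\vee\mu_j}$ is a larger solution with the same integral. The two limits coincide, so they equal $u^*$.
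\end{proof}

\begin{proposition}\label{prop:red}
If $u\le Cu^*$ for some constant $C$, then $u=u^*$.
\end{proposition}

\begin{proof}
Let $w=u-u^*$ and $V=u^{q-1}$. Choose $\ee\in(0,1)$ with $\ee w\le u^*/2$, and set $\tilde u=u^*-\ee w$. Since $(1+\ee)u^*=\tilde u+\ee u$, convexity shows that $\tilde u$ is a supersolution. We claim that $u_\mu\le\tilde u$ for every $\mu\in\M(u)$. Taking the supremum will then give $w=0$.

Suppose that $z=(u_\mu-\tilde u)_+$ is not zero. We have $z\le w$ and $z\le K\mu$. As $\tilde u$ is comparable to $u$, Kato's inequality gives $Lz+c_1Vz\le0$ with $c_1\in(0,1)$. Put
\[
m=\sup\frac z{K\mu},\qquad\kappa=\frac{c_1}q,\qquad z'=\big(z-(1-\kappa)mK\mu\big)_+ .
\]
Then $z'\not\equiv0$ and $z'\le\kappa z$. A second use of Kato's inequality gives $Lz'+qVz'\le0$.

Let $\mu'\in\M(u)$. We have $u_{\mu'}+z'\le u$, and hence $(u_{\mu'}+z')^q-u_{\mu'}^q\le qVz'$. So $u_{\mu'}+z'$ is a subsolution, and it lies below $K(\mu+\mu')$. By Lemma \ref{lem:star} it is at most $u^*$. The supremum over $\mu'$ yields $u^*+z'\le u^*$, a contradiction.
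\end{proof}

\section{The range $q>1+2s$}\label{sec:large}

\subsection{A Keller--Osserman estimate}

We state the estimate in a form that will also serve in Section \ref{sec:exotic}.

\begin{lemma}\label{lem:KO}
Let $E\subset\partial\Omega$ be compact and $\varrho=\dist(\cdot,E)$. Let $\omega=z\,dx+\lambda$, where $\lambda$ is a finite measure on $E$ and $0\le z\in L^1(\Omega)$ is continuous in $\R^n\setminus E$. Assume that $L\omega+z^q\le0$ in $\Omega$. Let $\zeta\in E$ and $r>0$, and suppose that for some $\gamma\in(a,n)$
\begin{equation}\label{thin}
\int_{B(\zeta,2r)}\varrho^{-\gamma}\le Ar^{n-\gamma}.
\end{equation}
Then, with $C=C(n,s,q,\gamma,A)$,
\begin{equation}\label{KO1}
\int_{B(\zeta,r)}z\le Cr^nJ_r\omega(\zeta)^{1/q}.
\end{equation}
If $\lambda=0$ and \eqref{thin} holds for all $r>0$, then $J_rz(\zeta)\le Cr^{-a-2s}$ for all $r>0$.
\end{lemma}

\begin{proof}
Put $\beta=\gamma(q-1)>2s$. After decreasing $\gamma$ we may assume $\beta<n+2s$. Let $I(y)=J_{\varrho(y)}\omega(y)$. By \eqref{up1} with $V=z^{q-1}$, the mean of $z$ over $B(y,\varrho(y)/2)$ is at most $CI(y)^{1/q}$. Integrate this over $y\in B(\zeta,2r)$. Fubini's theorem, H\"older's inequality and \eqref{thin} give
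\[
\int_{B(\zeta,r)}z\le C\int_{B(\zeta,2r)}I^{1/q}\le C\Big(\int_{B(\zeta,2r)}\varrho^\beta I\Big)^{1/q}r^{(n-\gamma)/q'}.
\]
For every $\eta\in\R^n$,
\[
\int_{B(\zeta,2r)}\frac{\varrho(y)^\beta\,dy}{(\varrho(y)+|y-\eta|)^{n+2s}}\le\frac{Cr^{n+\beta}}{(r+|\eta-\zeta|)^{n+2s}} .
\]
This is clear if $|\eta-\zeta|\ge4r$. Otherwise we bound the integrand by $|y-\eta|^{\beta-n-2s}$. Hence $\int_{B(\zeta,2r)}\varrho^\beta I\le Cr^{n+\beta}J_r\omega(\zeta)$, and \eqref{KO1} follows.

If $\lambda=0$, let $N=\sup_{t\ge r}t^{a+2s}J_tz(\zeta)$, which is finite because $a<n$. By \eqref{cake} and \eqref{KO1}, $N\le CN^{1/q}$. So $N\le C$.
\end{proof}

For $E=\partial\Omega$, condition \eqref{thin} holds with any $\gamma<1$. Since $a<1$ exactly when $q>1+2s$, the lemma and \eqref{up1} show that every solution satisfies
\begin{equation}\label{KO}
u\le C\delta^{-a}\qquad\text{if }q>1+2s .
\end{equation}

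\subsection{The energy estimate}

The next result damps the exterior data of $u$ in such a way that the energy becomes finite, while the mean of the resulting potential near a given point equals that of $u$.

\begin{proposition}\label{prop:energy}
Let $q>1$ and let $u>0$ be a solution with $u\le M\delta^{-a}$. Let $D=D_j$, let $\psi$ be a bump at $x\in D$, and set
\[
V=u^{q-1},\quad f=F_Du,\quad g=G_D^V\psi,\quad g_0=G_D\psi,\quad\phi=g/g_0,\quad h=G_D(\phi f).
\]
Then $0\le\phi\le1$ and
\begin{equation}\label{energy}
\int h\psi=\int u\psi,\qquad\int_Dh^qg_0\le C\int u\psi,
\end{equation}
where $C$ depends on $M$ but not on $j$, $x$ or $u$.
\end{proposition}

\begin{proof}
By \eqref{poisson}, $u=G_D^Vf$ in $D$. Therefore $\int h\psi=\int gf=\int u\psi$. We prove the inequality in four steps, writing $Z=\phi u$.

\medskip
(1) \emph{The function $Z$ has finite energy.} Let $g_q=G_D^{qV}\psi$. By \eqref{holder}, $\phi^qg_0\le g_q$. The resolvent identity gives $g-g_q=(q-1)G_D^V(Vg_q)$. Multiplying by $f$ and integrating, we get $(q-1)\int uVg_q\le\int u\psi$. Hence
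\begin{equation}\label{Z}
\int_DZ^qg_0\le\frac1{q-1}\int u\psi .
\end{equation}

(2) \emph{Harnack inequalities.} We have $V\le Cd^{-2s}$. Test $Lg+Vg=\psi$ with a cut-off that equals $1$ on $\supp\psi$ and is supported in $B(x,d(x)/2)$. This gives $1\le Cd(x)^nJ_{d(x)}g(x)$, so that
\begin{equation}\label{psi}
\psi\le CJ_{d(x)}g(x).
\end{equation}
Lemma \ref{lem:low}(ii), \eqref{up1} and \eqref{psi} now give, for $\xi\in D$,
\begin{equation}\label{harnack}
u(\xi)\asymp d(\xi)^{2s}J_{d(\xi)}u(\xi),\qquad g(\xi)\asymp d(\xi)^{2s}J_{d(\xi)}g(\xi).
\end{equation}
In particular $f\le Cd^{-2s}u$. Since $g_0\asymp\Gb(x,\cdot)$, we also get $Z\asymp Z(y)$ on $B(y,d(y)/2)$. By \eqref{green2},
\begin{equation}\label{split}
h(y)\le CZ(y)+C\int_D\frac{\Gb(y,z)}{\Gb(x,z)}\,g(z)f(z)\,dz .
\end{equation}

(3) \emph{A pointwise bound for $h$.} Fix $y\in D$ and put
\[
r(z)=\tfrac1{100}\min\{d(x)+|z-x|,\ d(y)+|z-y|\}\ge\tfrac1{100}d(z).
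\]
Cover $D$ by balls $B_i=B(z_i,r_i)$, $r_i=r(z_i)$, with bounded overlap. Let $B_i'\subset B_i$ be inner balls. On $B_i'$ we have $d\asymp r_i$. Hence, for a fixed $N$,
\[
B_i'\subset\mathcal C(x)\cup\mathcal C(y),\qquad\text{where }\ \mathcal C(p)=\{\xi\in D:\ |\xi-p|\le Nd(\xi)\}.
\]

Let $z\in B_i\cap D$ and $\xi\in B_i'$. If $B(z,r_i)$ meets $\supp\psi$, then $r_i+|z-x|\le d(x)$, and \eqref{psi} gives $\psi\le CJ_{r_i}g(z)$. In every case, \eqref{up2} and \eqref{harnack} yield
\[
g(z)\le CJ_{r_i}g(z)\,G_D^V\chi_{2B_i}(z)\le Cr_i^{-2s}g(\xi)\,G_D^V\chi_{2B_i}(z).
\]
By symmetry and \eqref{harnack}, $\int f\,G_D^V\chi_{2B_i}=\int_{2B_i\cap D}u\le Cr_i^nu(\xi)$. Therefore
\[
\int_{B_i\cap D}gf\le Cr_i^{n-2s}g(\xi)u(\xi).
\]
The quotient in \eqref{split} is comparable to
\[
\frac{d(y)^s\,(d(x)+|z-x|)^n}{d(x)^s\,(d(y)+|z-y|)^n},
\]
so it varies by a bounded factor on $B_i\cap D$. The contribution of $B_i$ to \eqref{split} is thus at most $Cr_i^{n-2s}\Gb(y,\xi)Z(\xi)$. Averaging over $\xi\in B_i'$ and summing in $i$, we obtain
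\[
h(y)\le CZ(y)+C\int_{\mathcal C(x)\cup\mathcal C(y)}\Gb(y,\xi)\,d(\xi)^{-2s}Z(\xi)\,d\xi .
\]
By \eqref{one} and Jensen's inequality, the same bound holds with $h^q$ and $Z^q$ in place of $h$ and $Z$.

\medskip
(4) \emph{Integration in $y$.} We multiply this last bound by $g_0(y)\asymp\Gb(x,y)$ and integrate. In view of \eqref{Z}, it remains to show that
\begin{equation}\label{schur}
\int_{Y}\Gb(x,y)\Gb(y,\xi)\,dy\le Ct^{2s}\,\Gb(x,\xi),\qquad t=d(\xi),\quad Y=\{y\in D:\ \xi\in\mathcal C(x)\cup\mathcal C(y)\}.
\end{equation}
If $|x-\xi|>2Nt$, then $|y-\xi|\le Nt$ on $Y$. There $\Gb(x,y)\le C\Gb(x,\xi)$ and $\Gb(y,\xi)\le Ct^{2s-n}$, and \eqref{schur} follows. If $|x-\xi|\le2Nt$, then $\Gb(x,\xi)\asymp d(x)^st^{s-n}$. Since $n>2s$, the integral is at most
\[
C\,d(x)^st^s\int_{\R^n}\frac{|x-y|^{2s-n}}{(t+|x-y|)^n}\,dy=C\,d(x)^st^{3s-n}.
\]
This proves \eqref{schur} and the proposition.
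\end{proof}

\begin{theorem}\label{thm:large}
Let $q>1$. Every solution with $\sup\delta^au<\infty$ satisfies $u=u^*$. In particular, if $q>1+2s$, every solution of \eqref{P} is an increasing limit of solutions $u_\mu$ with $\mu\in\E$.
\end{theorem}

\begin{proof}
We may assume $u>0$. Fix $x\in\Omega$ and a mollifier $\psi$ of radius $\delta(x)/8$ centred at $x$. It is a bump at $x$ in $D_j$ for all large $j$. Let $f_j,\phi_j,h_j$ be as in Proposition \ref{prop:energy}, and let $0<\ee<1$.

We have $u+G_{D_j}(u^q)=G_{D_j}f_j$ in $D_j$, and $\ee\phi_jf_j\le f_j$. Monotone iteration between $0$ and $u$ produces $v_j$, vanishing outside $D_j$, with
\[
0\le v_j\le u,\qquad v_j+G_{D_j}(v_j^q)=\ee h_j .
\]
Since $v_j\le\ee h_j$, \eqref{energy} gives $\int v_j\psi\ge(\ee-C\ee^q)\int u\psi$. Fix $\ee$, independent of $x$, so that the factor is at least $\ee/2$.

As $f_j\to0$ locally uniformly, a subsequence of $v_j$ converges locally uniformly and in $L^1$ to a solution $v\le u$. By Fatou's lemma, $v+G(v^q)\le\liminf h_j$. By \eqref{energy} and Fatou's lemma again, $(\liminf h_j)^q\delta^s$ is integrable. So $v+G(v^q)=K\mu$ with $\mu\in\E$, and $v=u_\mu\le u^*$. We have proved that
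\[
\int u^*\psi\ge\frac\ee2\int u\psi .
\]
Both $u$ and $u^*$ satisfy the Harnack inequality \eqref{harnack} with $d=\delta$. Hence $u(x)\le Cu^*(x)$ with $C$ independent of $x$, and Proposition \ref{prop:red} applies. The last assertion follows from \eqref{KO}.
\end{proof}

\section{The subcritical range}\label{sec:sub}

When $q<q_c$ the estimate \eqref{KO} is not at our disposal. On the other hand, every finite measure has finite energy by \eqref{Lp}. Moreover, $\mu_k\to\mu$ weakly implies $u_{\mu_k}\to u_\mu$ locally uniformly. Indeed, \eqref{Lp} with $p>q$ allows us to pass to the limit in the equation of Lemma \ref{lem:mod}(iii).

\begin{theorem}\label{thm:sub}
If $1<q<q_c$, every solution of \eqref{P} satisfies $u=u^*$.
\end{theorem}

\begin{proof}
Assume $u>0$, and let $\Sigma$ be the set of $\zeta\in\partial\Omega$ such that $k\dirac_\zeta\in\M(u)$ for all $k>0$. It is closed. The function $w=u-u^*$ solves
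\[
Lw+Ww=0,\qquad W=q\int_0^1(u^*+tw)^{q-1}dt\ \ge u^{q-1}.
\]
By \eqref{poisson}, $w=G_{D_j}^Wf_j$ in $D_j$, with $f_j=F_{D_j}w$.

\medskip
(1) \emph{If $B$ is a ball with $\overline B\cap\Sigma=\emptyset$, then $G_{D_j}(\chi_Bf_j)\to0$ in $L^1$ and locally uniformly.}

By \eqref{up1} it suffices to prove the convergence in $L^1$. Suppose it fails. Along a subsequence there are $0\le\tilde f_j\le\chi_Bf_j$ such that the functions $h_j=G_{D_j}\tilde f_j$ have a fixed positive integral. By \eqref{Lp}, a further subsequence converges locally uniformly and in $L^1$ to some $K\lambda$ with $\lambda\ne0$. By \eqref{green2} the limit is bounded away from $\overline B$, so $\supp\lambda\subset\overline B$.

Let $\mu\in\M(u)$. Since $\tilde f_j\le F_{D_j}(u-u_\mu)$, monotone iteration produces $z_j$ with
\[
0\le z_j\le u-u_\mu,\qquad z_j+G_{D_j}\big((u_\mu+z_j)^q-u_\mu^q\big)=h_j .
\]
We have $z_j\le h_j$, and $G_{D_j}\psi\le C_\psi\dist(\cdot,D_j^c)^s$ for every test function $\psi$. So \eqref{Lp} with $p>q$ and Vitali's theorem let us pass to the limit along a subsequence. We find that $u_\mu+z_j\to u_{\mu+\lambda}$. Thus $\mu+\lambda\in\M(u)$.

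It follows that $k\lambda\in\M(u)$ for all $k$. The same then holds for every multiple of the restriction of $\lambda$ to a ball. Shrinking the ball to a point of $\supp\lambda$, we see that this point belongs to $\Sigma$. This is a contradiction.

If $\Sigma$ is empty, we take $B\supset\overline\Omega$ and obtain $w=0$. From now on $\Sigma\ne\emptyset$, so that $u^*>0$. We write
\[
\varrho=\dist(\cdot,\Sigma),\qquad R(x)=\frac{J_{\varrho(x)}w(x)}{J_{\varrho(x)}u^*(x)} .
\]

(2) \emph{Upper bounds for $w$.} Let $x\in\Omega$, $\varrho=\varrho(x)$ and $B=B(x,\varrho/2)$. The functions $p_j=G_{D_j}^W(\chi_{B^c}f_j)\le w$ are continuous in $B$ by \eqref{green}, and solve $Lp_j+Wp_j=0$ in $B\cap D_j$. By step (1) they converge to $w$ in $B\cap\Omega$. Let $U=D_j\cap B(x,\varrho/8)$. Since $Lu^*+Wu^*\ge0$, Lemmas \ref{lem:up} and \ref{lem:low}(i) give
\[
p_j(x)\le CJ_\varrho w(x)\,G_U^W1(x),\qquad u^*(x)\ge cJ_\varrho u^*(x)\,G_U^W1(x).
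\]
We let $j\to\infty$ here and in \eqref{up1}. Using $W\ge w^{q-1}$, we get
\begin{equation}\label{wup}
w(x)\le CR(x)u^*(x),\qquad\int_{B(x,\varrho/4)}w\le C\varrho^nJ_\varrho w(x)^{1/q}.
\end{equation}

(3) \emph{A lower bound for $u^*$.} Let $\zeta\in\Sigma$. By \eqref{bump} and $q<q_c$,
\[
\int u^*\psi_t\ge k\int K(\cdot,\zeta)\psi_t-k^q\int K(\cdot,\zeta)^q\,G\psi_t\ge ck\,t^{s-n}-Ck^qt^{(s-n)q+2s}.
\]
Taking for $k$ a small multiple of $t^{n-s-a}$, we get $\int u^*\psi_t\ge ct^{-a}$. Hence $J_{\varrho(x)}u^*(x)\ge c\varrho(x)^{-a-2s}$ for all $x\in\Omega$. Lemma \ref{lem:low}(iii) then shows that $u^*\ge c\,J_\varrho u^*(x)^{1/q}$ on an inner ball of $B(x,\varrho/4)$. With \eqref{wup}, this gives
\[
\int_{B(x,\varrho/4)}w\le C\int_{B(x,\varrho/4)}R^{1/q}u^* .
\]
We sum over a cover by such balls with bounded overlap. For $\zeta\in\Sigma$ and $r>0$ we obtain
\begin{equation}\label{sublin}
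\int_{B(\zeta,r)}w\le C\int_{B(\zeta,2r)}R^{1/q}u^* .
\end{equation}

(4) \emph{The function $R$ is bounded.} Fix $\zeta\in\Sigma$. Let $m(r)$ and $m^*(r)$ be the integrals of $w$ and $u^*$ over $B(\zeta,r)$, and let $Q(r)=J_rw(\zeta)/J_ru^*(\zeta)$. Put $w_1=w\chi_{B(\zeta,4r)}$ and
\[
H(\xi)=\sup_{t>0}\frac{\int_{B(\xi,t)}w_1}{\int_{B(\xi,t)}u^*}.
\]
The kernel of $J$ is radially decreasing, so $R\le H+CQ(r)$ in $B(\zeta,2r)\cap\Omega$. By the Besicovitch covering theorem, the set $\{H>\tau\}$ has measure at most $Cm(4r)/\tau$ with respect to $u^*dx$. Since $1/q<1$, \eqref{sublin} yields
\[
m(r)\le Cm^*(2r)^{1/q'}m(4r)^{1/q}+CQ(r)^{1/q}m^*(2r).
\]
Inserting this in \eqref{cake} and using H\"older's inequality, we get $Q(r)\le C\sup_{t\ge r}Q(t)^{1/q}$. The supremum is finite, so $Q\le C$ uniformly in $\zeta$ and $r$.

Choosing $\zeta$ nearest to $x$ and $r=\varrho(x)$ gives $R(x)\le C$. By \eqref{wup}, $u\le Cu^*$, and Proposition \ref{prop:red} concludes the proof.
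\end{proof}

\section{Flat points and the classification of solutions}\label{sec:trace}

\subsection{Flat points of a potential}

Let $0\le V\in C(\Omega)$, $V_k=\min\{V,k\}$ and $T_k=G_\Omega^{V_k}1$. By \cite[Section 4]{DGV}, $T_k$ decreases to the very weak solution $T_V$ of \eqref{PV} with $f=1$, and $T_V=G(1-VT_V)$. We define
\[
\theta_V(\zeta)=\limsup_{x\to\zeta}\frac{T_V(x)}{\delta(x)^s},\qquad\zeta\in\partial\Omega .
\]
We call $\zeta$ a \emph{flat point} of $V$ if $\theta_V(\zeta)=0$. By \eqref{holder}, the potentials $V$ and $qV$ have the same flat points. For $s=1$, the truncation used in the next proof appears in \cite{PW}.

\begin{lemma}\label{lem:flat}
The function $\theta_V$ is upper semicontinuous. Let $\mu$ be a finite measure on $\partial\Omega$, and let $z\ge0$ be continuous in $\Omega$.

\noindent{\rm(i)} If $z\le K\mu$ and $Lz+Vz\le0$, then $\int z\le\int\theta_V\,d\mu$.

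\noindent{\rm(ii)} If $z=K\mu-GF$ with $0\le F\le Vz$ and $F\delta^s\in L^1(\Omega)$, then $\int z\ge\int\theta_V\,d\mu$.
\end{lemma}

\begin{proof}
The boundary values of $T_k/\delta^s$ are the continuous functions
\[
\theta_k(\zeta)=\int_\Omega K(y,\zeta)(1-V_kT_k)\,dy .
\]
They decrease with $k$, and $\theta_k\ge\theta_V$. By Fatou's lemma, $0\le\lim\theta_k(\zeta)\le\int K(\cdot,\zeta)(1-VT_V)$. By \eqref{bump} and dominated convergence, the last integral is the limit of $\int\psi_tT_V\delta^{-s}$ as $t\to0$. It is therefore at most $\theta_V(\zeta)$. Thus $\theta_k\downarrow\theta_V$.

In case (i), $(L+V_k)(K\mu-z)\ge V_kK\mu$, so that $K\mu-z\ge G_\Omega^{V_k}(V_kK\mu)$. Integration gives $\int z\le\int(1-V_kT_k)K\mu=\int\theta_k\,d\mu$.

In case (ii), we multiply $z=K\mu-GF$ by $1-V_kT_k$ and integrate:
\[
\int z=\int\theta_k\,d\mu+\int T_k(V_kz-F)\ge\int\theta_V\,d\mu-C\int_{\{V>k\}}F\delta^s .
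\]
In both cases we conclude by letting $k\to\infty$.
\end{proof}

\subsection{The trace}

\begin{definition}
The \emph{trace} of a solution $u$ is the pair $(S_u,\nu_u)$. Here $S_u$ is the set of flat points of $V=u^{q-1}$, and $\nu_u$ is the supremum of the measures $\mu\in\M(u)$ that are concentrated on $S_u^c=\partial\Omega\setminus S_u$.
\end{definition}

By Lemma \ref{lem:flat}(ii),
\begin{equation}\label{finite}
\int\theta_V\,d\mu\le\int u\qquad\text{for all }\mu\in\M(u).
\end{equation}
Since $\M(u)$ is closed under maxima, $\nu_u$ is $\sigma$-finite and is the limit of an increasing sequence in $\M(u)$. For a Borel set $\Gamma\subset\partial\Omega$ and a Borel measure $\nu$ on $\partial\Omega$ we put
\[
u_{\Gamma,\nu}=\sup\{u_\mu:\ \mu\in\E,\ \mu\le\nu\text{ on }\partial\Omega\setminus\Gamma\}.
\]

\begin{theorem}[Classification]\label{thm:trace}
Let $1<q<q_c$ or $q>1+2s$.

\noindent{\rm(i)} Every solution satisfies $u=u_{S_u,\nu_u}$.

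\noindent{\rm(ii)} Two solutions satisfy $u\le v$ if and only if $S_u\setminus S_v$ is polar and $\nu_u\le\nu_v$ on $S_v^c$. In particular, a solution is determined by its trace.

\noindent{\rm(iii)} Let $q>1+2s$, let $\Gamma$ be a Borel set, and let $\nu$ be the limit of an increasing sequence in $\E$. Then $u=u_{\Gamma,\nu}$ is a solution, $\Gamma\setminus S_u$ is polar, and $\nu_u=\nu$ on $S_u^c$.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{Mu}
\M(u)=\{\mu\in\E:\ \mu\le\nu_u\text{ on }S_u^c\}.
\end{equation}
The inclusion $\subset$ holds by definition. For the other, split $\mu$ into its restrictions $\mu_1$ to $S_u^c$ and $\mu_2$ to $S_u$. The measure $\mu_1\le\nu_u$ is an increasing limit of elements of $\M(u)$, so it lies in $\M(u)$. Hence $z=(u_\mu-u)_+\le u_\mu-u_{\mu_1}\le K\mu_2$. By Kato's inequality $Lz+u^{q-1}z\le0$, and Lemma \ref{lem:flat}(i) gives $z=0$.

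Now (i) follows from \eqref{Mu} and Theorems \ref{thm:large} and \ref{thm:sub}. If $u\le v$, then $S_u\subset S_v$ and $\M(u)\subset\M(v)$, which gives the conditions in (ii). Conversely, these conditions and \eqref{Mu} imply $\M(u)\subset\M(v)$, and so $u=u^*\le v^*=v$.

In (iii), the family that defines $u$ is closed under maxima and is bounded in $L^1$ by \eqref{KO}. As in Lemma \ref{lem:star}, $u$ is a solution, and $u=\lim u_{\mu_j}$ for an increasing sequence $\mu_j$ of the family. If $\mu\in\E$ is concentrated on $\Gamma\setminus S_u$, then \eqref{finite} applies to all its multiples, so $\mu=0$. Thus $\Gamma\setminus S_u$ is polar. Clearly $\nu_u\ge\nu$ on $S_u^c$.

Finally, let $\mu\in\M(u)$ be concentrated on $S_u^c$. Apply Lemma \ref{lem:flat}(ii) to $u_{\mu\vee\mu_j}-u_{\mu_j}$ with the potential $qV=qu^{q-1}$. We get
\[
\int\theta_{qV}\,d(\mu-\mu_j)_+\le\int(u-u_{\mu_j})\to0 .
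\]
As $\theta_{qV}>0$ on $S_u^c$, this forces $\mu\le\sup_j\mu_j$. Since $\mu(\Gamma)=0$, we conclude that $\mu\le\nu$.
\end{proof}

\begin{corollary}[Removable sets]\label{cor:rem}
Let $q>1+2s$ and let $E\subset\partial\Omega$ be compact. There is a nonzero solution that tends to zero at every point of $\partial\Omega\setminus E$ if and only if $E$ is not polar.
\end{corollary}

\begin{proof}
If $0\ne\mu\in\E$ is supported in $E$, take $u_\mu$. Conversely, a nonzero solution $u$ of this kind has some $0\ne\mu\in\M(u)$, by Theorem \ref{thm:large}. Let $\mu'$ be the restriction of $\mu$ to a compact subset of $\partial\Omega\setminus E$. Then $u_{\mu'}\le\min\{u,K\mu'\}$ is bounded. So is $K\mu'=u_{\mu'}+G(u_{\mu'}^q)$, and hence $\mu'=0$. Thus $\mu$ is supported in $E$.
\end{proof}

\begin{remarks}
1) If $q\ge(1+s)/(1-s)$, then \eqref{layer} and Jensen's inequality give $\E=\{0\}$. By Theorem \ref{thm:large}, zero is the only solution.

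2) For smaller $q$, finite energy has a familiar meaning, which we do not use. The function $K\mu$ is comparable to $\delta^{s-1}$ times the classical Poisson integral of $\mu$. So $\E$ is the positive cone of the Besov space $B^{-\alpha}_{q,q}(\partial\Omega)$ with $\alpha=(1+s)/q-(1-s)$. The polar sets are the null sets of the Bessel capacity $C_{\alpha,q'}$, see \cite{AH,MVbook}.
\end{remarks}

\section{The range $q_c\le q\le1+2s$. Solutions that are not $\sigma$-moderate}\label{sec:exotic}

\begin{theorem}\label{thm:exotic}
Let $q_c\le q\le1+2s$ and $M>0$. There exist a solution $u$ of \eqref{P} with $\int_\Omega u=M$, and a compact set $E\subset\partial\Omega$ of Hausdorff dimension zero, such that:

\noindent{\rm(i)} $u$ tends to zero at every point of $\partial\Omega\setminus E$;

\noindent{\rm(ii)} the only moderate solution below $u$ is zero.
\end{theorem}

Throughout this section $q_c\le q\le1+2s$. The lower bound on $q$ means that $a\le n-s$.

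\subsection{Solutions with mass on the boundary}

For a compact set $E\subset\partial\Omega$, let $\mathcal G(E)$ be the class of finite measures $\omega=u\,dx+\lambda$ such that $\lambda$ is supported in $E$, the function $u\ge0$ is continuous in $\Omega$ and tends to zero at every point of $\partial\Omega\setminus E$, and $L\omega+u^q=0$ in $\Omega$. The equation reads
\[
Lu+u^q=\Phi_\lambda,\qquad\Phi_\lambda(x)=c_{n,s}\int\frac{d\lambda(\zeta)}{|x-\zeta|^{n+2s}} .
\]
For $\lambda=0$ we recover solutions of \eqref{P}. In the linear theory, such measures occur as the outer charges of \cite{BKK1}. If $\omega\ne0$, then $u$ is smooth and positive in $\Omega$.

Let $\varrho=\dist(\cdot,E)$. By \eqref{green2}, $G\chi_{B(x,r)}(x)\le Cr^s\delta(x)^s$. So \eqref{up2} with $V=0$ gives
\begin{equation}\label{decay}
u(x)\le CJ_{\varrho(x)}\omega(x)\,\varrho(x)^s\delta(x)^s\le C|\omega|\,\delta(x)^s\varrho(x)^{-n-s}.
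\end{equation}
This only requires $L\omega\le0$ in $\Omega$. Together with interior regularity, it has the following consequence.

\begin{lemma}\label{lem:comp}
Let $\omega_k\in\mathcal G(E_k)$ have bounded mass, where $E_k$ lies within distance $\ee_k\to0$ of $E$. Then a subsequence converges weakly, as measures on $\overline\Omega$, to an element of $\mathcal G(E)$. The densities converge locally uniformly in $\Omega$.
\end{lemma}

\begin{lemma}\label{lem:finite}
Let $F\subset\partial\Omega$ be finite. For every measure $\lambda$ on $F$ there is exactly one element $\omega_\lambda=U_\lambda\,dx+\lambda$ of $\mathcal G(F)$ with boundary part $\lambda$. It is increasing in $\lambda$, its mass is continuous in $\lambda$, and $U_0=0$.
\end{lemma}

\begin{proof}
Condition \eqref{thin} holds for $F$ with any $\gamma<n$ and all $r>0$. In this proof, constants may depend on $F$.

\medskip
(1) \emph{Existence.} Let $u_k$ be the solution, continuous in $\R^n$, of $Lu_k+u_k^q=\min\{\Phi_\lambda,k\}$ in $\Omega$. The sequence increases, and Lemma \ref{lem:KO} applies to $u_k\,dx+\lambda$. With $r=\diam\Omega$ it gives $\int u_k\le C(\int u_k+|\lambda|)^{1/q}$. So the sequence is bounded in $L^1$. By \eqref{decay} its limit has the required properties.

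\medskip
(2) \emph{Comparison.} Let $u_i\,dx+\lambda_i\in\mathcal G(F)$ with $\lambda_1\le\lambda_2$. The function $z=(u_1-u_2)_+$ is a subsolution of \eqref{P} and is continuous outside $F$. By the last part of Lemma \ref{lem:KO} and \eqref{decay},
\[
z\le C\delta^s\varrho^{-a-s}\le C\delta^s\varrho^{-n},\qquad\varrho=\dist(\cdot,F).
\]
Thus $z\le K\mu$ for a measure $\mu$ on $F$. By Lemma \ref{lem:mod}, $z\le v$, where $v+G(v^q)=K\mu'$ and $\mu'\le\mu$.

Suppose that $\mu'$ has an atom at $\zeta$. By \eqref{bump} and dominated convergence, $\int v^qG\psi_t=o(t^{s-n})$ as $t\to0$. Hence $\int v\psi_t\ge ct^{s-n}$ for small $t$, with some $c>0$. By Jensen's inequality and $q\ge q_c$,
\[
\int_{\supp\psi_t}v^q\delta^s\ge c\,t^{n+s-(n-s)q}\ge c .
\]
The supports are disjoint for $t=2^{-i}$, which contradicts $v^q\delta^s\in L^1$. So $\mu'=0$ and $z=0$. This proves uniqueness and monotonicity, and shows that $\omega_\lambda$ does not depend on the choice of $F$.

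\medskip
(3) \emph{Continuity.} If $\lambda_k\to\lambda$ on $F$, the functions $U_{\lambda_k}$ have a common integrable majorant by step (2). The claim follows from Lemma \ref{lem:comp} and uniqueness.
\end{proof}

\subsection{Replacing an atom by a cluster}

The hypothesis $q\le1+2s$ is used only in the next lemma.

\begin{lemma}\label{lem:amp}
Let $\zeta\in\partial\Omega$ and $\ee>0$. Among the finitely supported measures $\lambda$ on $\partial\Omega\cap B(\zeta,\ee)$ with $|\lambda|=\ee$, the mass $|\omega_\lambda|$ is unbounded.
\end{lemma}

\begin{proof}
Take such measures $\lambda_k$ converging weakly to a positive multiple of the surface measure on $\partial\Omega\cap B(\zeta,\ee/2)$. For $x\in\Omega$ near $\zeta$ we have $\lim_kJ_{\delta(x)}\lambda_k(x)\ge c_\ee\delta(x)^{-1-2s}$. By Lemma \ref{lem:low}(iii),
\[
\liminf_kU_{\lambda_k}(x)\ge c_\ee\min\{\delta(x)^{-1},\ \delta(x)^{-(1+2s)/q}\}\ge c_\ee\delta(x)^{-1}.
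\]
The right-hand side is not integrable near $\zeta$, and Fatou's lemma gives the result.
\end{proof}

\begin{lemma}\label{lem:split}
Let $\lambda$ be finitely supported, let $\mathcal N$ be a weakly open set of measures containing $\omega_\lambda$, and let $\ee>0$. There is a finitely supported $\lambda'$, with support within distance $\ee$ of $\supp\lambda$, such that
\[
|\lambda'|<\ee,\qquad|\omega_{\lambda'}|=|\omega_\lambda|,\qquad\omega_{\lambda'}\in\mathcal N .
\]
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_0+m\dirac_\zeta$ with $m>0$ and $\lambda_0(\{\zeta\})=0$. Let $M=|\omega_\lambda|$, so that $|\omega_{\lambda_0}|<M$. By Lemma \ref{lem:amp} there are finitely supported measures $\sigma_k$ in $B(\zeta,1/k)$ with $|\sigma_k|=1/k$ and $|\omega_{\lambda_0+\sigma_k}|>M$. By continuity there are $t_k\in(0,1)$ such that $\omega_k=\omega_{\lambda_0+t_k\sigma_k}$ has mass exactly $M$.

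We claim that $\omega_k\to\omega_\lambda$. By Lemmas \ref{lem:comp} and \ref{lem:finite}, every limit point has the form $\omega_{\bar\lambda}$, with $\supp\bar\lambda\subset\supp\lambda$, $\bar\lambda\ge\lambda_0$ and $|\omega_{\bar\lambda}|=M$. Let $\zeta'$ be an atom of $\lambda_0$. For small $r$ and large $k$, the distance to $\supp(\lambda_0+\sigma_k)$ equals $|\cdot-\zeta'|$ on $B(\zeta',2r)$. So \eqref{KO1} gives, uniformly in $k$,
\[
\omega_k\big(B(\zeta',r)\big)\le\lambda_0(\{\zeta'\})+CM^{1/q}r^{n-(n+2s)/q}.
\]
The exponent is positive because $a<n$. Hence $\bar\lambda=\lambda_0+\bar m\dirac_\zeta$ for some $\bar m\ge0$. The mass $|\omega_{\bar\lambda}|$ is strictly increasing in $\bar m$, so $\bar m=m$. This proves the claim.

Thus one atom can be replaced by a cluster of arbitrarily small mass and diameter, without changing the total mass and without leaving $\mathcal N$. We do this in turn for each of the original atoms of $\lambda$.
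\end{proof}

\subsection{Proof of Theorem \ref{thm:exotic}}

For a finite set $F\subset\partial\Omega$, let $F^r=\{\zeta\in\partial\Omega:\dist(\zeta,F)\le r\}$.

\medskip
(1) \emph{Given $F$ and $j$, the following holds for all small $r$: if a solution $v\in\mathcal G(F^r)$ lies below some $K\mu$ with $|\mu|\le j$, then $\int v\le1/j$.}

Otherwise we find $r_k\to0$ and such solutions $v_k$ with $\int v_k>1/j$. They are equi-integrable by \eqref{Lp}. By Lemma \ref{lem:comp}, a subsequence converges to a nonzero element of $\mathcal G(F)$ with no boundary part. This contradicts $U_0=0$.

\medskip
(2) \emph{The induction.} By Lemma \ref{lem:finite} there is a multiple $\lambda_1$ of a Dirac mass with $|\omega_{\lambda_1}|=M$. Suppose that $\lambda_j$ has been chosen, with finite support $F_j$ and $|\omega_{\lambda_j}|=M$. Then $\lambda_j\ne0$, so we can pick $\chi_j\in C_c(\Omega)$ with $0\le\chi_j\le1$ and $\int\chi_j\,d\omega_{\lambda_j}>M-2|\lambda_j|$.

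Next choose $r_j>0$ so small that step (1) holds for $F_j$ and $j$, that $r_j^{1/j}\,\#F_j\le1$, and that $r_j\le r_{j-1}/2$ when $j\ge2$. The set
\[
\mathcal N_j=\Big\{\omega:\ \int\chi_i\,d\omega>M-2|\lambda_i|\ \text{ for }i\le j\Big\}
\]
is weakly open, and by induction it contains $\omega_{\lambda_j}$. Lemma \ref{lem:split} provides $\lambda_{j+1}$ with
\[
\supp\lambda_{j+1}\subset F_j^{r_j/2},\qquad|\lambda_{j+1}|<2^{-j},\qquad|\omega_{\lambda_{j+1}}|=M,\qquad\omega_{\lambda_{j+1}}\in\mathcal N_j .
\]

(3) \emph{The limit.} The compact sets $E_j=F_j^{r_j}$ decrease. Their intersection $E$ is covered by $\#F_j$ balls of radius $r_j$ for each $j$, so it has Hausdorff dimension zero. By Lemma \ref{lem:comp}, a subsequence of $\omega_{\lambda_j}$ converges to some $\omega=u\,dx+\lambda\in\mathcal G(E)$ with $|\omega|=M$. For every $i$,
\[
\int_\Omega u\ge\int\chi_i\,d\omega\ge M-2|\lambda_i| .
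\]
Therefore $\int u=M$ and $\lambda=0$. So $u$ solves \eqref{P} and satisfies (i).

Let $v\le u$ be a moderate solution. Then $v\in\mathcal G(E_j)$ for all $j$, and step (1) gives $\int v\le1/j$ for all large $j$. Hence $v=0$, which is (ii). \qed

\begin{remarks}
1) By Theorem \ref{thm:large}, these solutions satisfy $\sup\delta^au=\infty$. So the Keller--Osserman bound fails in this range, even with a constant that depends on the solution.

2) The proof of \eqref{Mu} is valid for every $q>1$. Here $\M(u)=\{0\}$, so $S_u$ is polar and $\nu_u=0$. Up to a polar set, $u$ has the trace of the zero solution. Thus Theorem \ref{thm:trace}(i) and (ii) fail for $q_c\le q\le1+2s$. Corollary \ref{cor:rem} fails too. Indeed, for $\mu\in\E$ supported in $E$ we have $u_\mu\in\mathcal G(E_j)$ for all $j$, so $\mu=0$ and $E$ is polar.
\end{remarks}

\section{Auxiliary results. Proofs of the local estimates}\label{sec:aux}

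\begin{proof}[Proof of Lemma \ref{lem:up}]
Let $\omega_\ee$ equal $(p-\ee)_+dx$ in $B$ and $\omega$ outside $B$. Kato's inequality gives $L\omega_\ee+Vp\chi_{\{p>\ee\}}\le b$ in $B\cap\mathcal O$. In the open set $B\cap\{p<\ee\}$, which contains $B\setminus\mathcal O$, the measure $\omega_\ee$ vanishes, so $L\omega_\ee\le0$ there. Letting $\ee\to0$, we get $L\omega+Vp\chi_{\mathcal O}\le b$ in all of $B$.

Test this with a cut-off $\chi$ that equals $1$ on $B(x,r/2)$ and is supported in $B$. Since $|L\chi|\le Cr^n(r+|\cdot-x|)^{-n-2s}$, we obtain the first bound in \eqref{up1}.

For the second we may assume, after mollifying, that $\omega$ is smooth. Let $y\in B(x,r/2)$ and $r/8<t<r/4$. The Poisson formula for the ball $B(y,t)$ gives
\[
p(y)\le Cbt^{2s}+C\int_{|\eta-y|>t}\frac{t^{2s}\,d\omega(\eta)}{(|\eta-y|^2-t^2)^s|\eta-y|^n}.
\]
The average of this kernel over $t$ is at most $Cr^{2s}(r+|\eta-x|)^{-n-2s}$. This proves \eqref{up1}.

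Let $N=Cr^{2s}A$ be the bound just obtained. Take a smooth $0\le\chi\le1$ with $\chi(x)=0$, $\chi=1$ outside $B(x,r/4)$, and $|L\chi|\le Cr^{-2s}$. The function $P=p\chi_{B(x,r/2)}-N\chi$ is continuous near $\overline U$ and nonpositive outside $U$. In $U$,
\[
(L+V)P\le b+CJ_r\omega(x)+CNr^{-2s}\le CA .
\]
By comparison $P\le CA\,G_U^V1$, which at $x$ is \eqref{up2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:low}]
We use a contact argument as in \cite{Si}. Let $0\le\chi\le1$ be continuous on $\R^n$, smooth in $U$, zero outside $U$, and not identically zero. Let $\tau$ be the largest number with $p\ge\tau\chi$ in $U$. Equality holds at some $y\in U$. The measure $\omega-\tau\chi\,dx$ is nonnegative and its density vanishes at $y$. Since $|y-\eta|\le r+|x-\eta|$ and $J_r\chi\le Cr^{-2s}$,
\begin{equation}\label{touch}
L\omega(y)\le\tau L\chi(y)-c_{n,s}J_r\omega(x)+C\tau r^{-2s}.
\end{equation}

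For (i) take $\chi=cr^{-2s}G_U^V1$. It is at most $1$ for small $c$, and it is continuous by the exterior ball condition. Adding $Vp(y)=\tau V\chi(y)$ to \eqref{touch} gives $\tau\ge cr^{2s}J_r\omega(x)$.

For (ii) and (iii) take a standard cut-off with $\chi(x)=1$, so that $p(x)\ge\tau$. Then \eqref{touch} gives $cJ_r\omega(x)\le(C+M)\tau r^{-2s}$ in case (ii), and $cJ_r\omega(x)\le C\tau r^{-2s}+\tau^q$ in case (iii).
\end{proof}

\section{Comments, extensions, and open problems}

\subsection{The limit $s\to1$}
The exceptional interval tends to $[(n+1)/(n-1),3]$, whereas there is no exceptional exponent for $s=1$. The two facts are compatible, since the sources $\Phi_\lambda$ on which Section \ref{sec:exotic} relies carry the factor $c_{n,s}\to0$.

\subsection{A finer trace}
We have not classified the solutions for $q_c\le q\le1+2s$, nor the removable sets in that range. Both questions require information beyond capacity. One would need to understand the Schr\"odinger operator with potentials much larger than $\delta^{-2s}$. For potentials with a supercritical point singularity, sharp kernel estimates are proved in \cite{ChS}.

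\subsection{Admissible traces in the subcritical range}
For $q<q_c$ the trace determines the solution, but we have not described which traces occur. The function $u_{\Gamma,\nu}$ is a solution exactly when it is integrable. It would be interesting to turn this into a geometric condition on $\Gamma$.

\noindent{\sc Keywords.} Fractional Laplacian, absorption, boundary trace, $\sigma$-moderate solutions, large solutions, Schr\"odinger operators, flat solutions.

\noindent{\sc Mathematics Subject Classification.} 35R11, 35J61, 35J10, 35J67, 31C35.

\end{document}
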